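\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem*{conj}{Conjecture (Cerveau--Sad)}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{marking}{Marking Theorem}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}

\begin{document}
\title[Topological classification of generalized curves]{The Cerveau--Sad conjecture and the topological classification of generalized curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two germs of holomorphic foliations in the plane, without saddle-nodes in their reductions, are topologically conjugate if and only if their reduced foliations are conjugate along the exceptional divisors. The monodromy of Mar\'{\i}n and Mattei classifies these germs. No genericity or rigidity assumption is made, and dicritical components are allowed. In particular the projective holonomy representations are topological invariants, as Cerveau and Sad conjectured in 1986.
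\end{abstract}
\maketitle

\section{Introduction}

This paper classifies, up to homeomorphism, the germs of holomorphic foliations at the origin of $\C^2$ that are generalized curves. For a germ $\F$, let $E:M\to(\C^2,0)$ be the minimal reduction of singularities, $\E$ the exceptional divisor and $\F^\sharp$ the reduced foliation. The germ is a \emph{generalized curve} if $\F^\sharp$ has no saddle-node. Non-invariant, or \emph{dicritical}, components of $\E$ are allowed. As in \cite{MM12}, a \emph{conjugacy} is a germ of homeomorphism that sends leaves to leaves and preserves the orientations of the ambient space and of the leaves. A germ conjugate to a generalized curve is again one \cite{CLS}. Objects attached to a second foliation $\F'$ carry a prime.

Our starting point is the following problem from \cite{CeS}.

\begin{conj}
Conjugate generalized curves have topologically conjugate projective holonomy representations.
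\end{conj}

A \emph{node} is a singular point of $\F^\sharp$ with positive real Camacho--Sad index. A \emph{cut-component} is a maximal connected union of invariant components of $\E$ no two of which meet at a node. A subgroup of $\mathrm{Diff}(\C,0)$ is \emph{rigid} if every orientation preserving topological conjugacy from it to another such subgroup is holomorphic. Non-solvable groups are rigid \cite{Sh,Na}.

Mar\'{\i}n \cite{Ma} treated foliations reduced by one blow-up. Mar\'{\i}n and Mattei \cite{MM12} introduced the monodromy of a foliation germ, and used it to prove the conjecture and to classify a generic class of non-dicritical germs. They assume that the singularities of $\F^\sharp$ are linearizable or resonant, and that every cut-component carries a non-solvable holonomy group. This was extended in \cite{MM14}, and then by Mar\'{\i}n, Mattei and Salem \cite[Theorem A]{MMS}, whose result is the most general that we know; see the survey \cite{MMS23}. It excludes certain chains between dicritical components (condition (TC)). It also requires a rigid holonomy group in every cut-component that contains a component with three or more singular points (condition (TR)). Under other hypotheses, Rosas \cite{Ro14} constructed conjugacies that extend to parts of the divisor. He also proved the topological invariance of nodes and of their indices \cite{Ro18}.

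We remove all these hypotheses.

\begin{thmI}
Let $\F$ and $\F'$ be conjugate generalized curves. There is an orientation preserving homeomorphism $g:\E\to\E'$, respecting self-intersections, dicritical components and singular points, with the following properties.
\begin{enumerate}[\rm(a)]
\item For each invariant component $D$ there is an orientation preserving germ of homeomorphism $\psi_D$, between transversals to $D$ and $g(D)$, that conjugates the holonomy representations:
\[
\psi_D\circ\mathcal H_D(\gamma)=\mathcal H'_{g(D)}(g\circ\gamma)\circ\psi_D,\qquad \gamma\in\pi_1(D\setminus\mathrm{Sing}\,\F^\sharp).
\]
\item Every real Camacho--Sad index $\CS(\F^\sharp,D,s)$ equals $\CS(\F'^\sharp,g(D),g(s))$.
\item Suppose that one component of a cut-component $\mathcal C$ has a rigid holonomy group. Then $\psi_D$ is holomorphic for all $D\subset\mathcal C$, and $g$ preserves the indices and the analytic types of all singular points on $\mathcal C$.
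\end{enumerate}
\end{thmI}

Assertion (a) is the conjecture. Assertion (c) recovers the analytic invariants of \cite{MM12,MMS}, one cut-component at a time. Its hypothesis cannot be dropped, since conjugate logarithmic foliations can have different indices \cite{Pa}.

The terms in condition (3) of our main result are defined in Sections \ref{s:prelim} and \ref{s:mon}.

\begin{thmII}
For generalized curves $\F$ and $\F'$ that are not already reduced, the following are equivalent:
\begin{enumerate}[\rm(1)]
\item the germs $\F$ and $\F'$ are conjugate;
\item there is a conjugacy $\Phi:(M,\E)\to(M',\E')$ between $\F^\sharp$ and $\F'^\sharp$, defined on neighborhoods of the exceptional divisors;
\item for suitable adequate curves, there is a geometric conjugation between the monodromies of $\F$ and $\F'$ that is realized over a complete system of transversals.
\end{enumerate}
Moreover, given a conjugacy $\Psi$ and a finite union $S$ of separatrices of $\F$, one can choose $\Phi$ so that it sends $S$ to $\Psi(S)$ and induces the same isomorphism as $\Psi$ between the local fundamental groups of the complements, up to an inner automorphism.
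\end{thmII}

In contrast with \cite[Theorem II]{MM12}, condition (3) asks nothing about Camacho--Sad indices or complex structures.

We follow the scheme of \cite{MM12}: start at a separatrix and extend a conjugacy piece by piece along the divisor. In that paper rigidity makes the conjugacy transversely holomorphic, so that singular points can be crossed by the theorem of Mattei and Moussu \cite{MaMo}. Without rigidity, the two singular points can have different indices and the transverse map can spiral. We cross them with a real flow instead. The resulting map no longer respects the transverse fibration, and we correct it by sliding along the leaves. Rosas \cite{Ro13} used such a sliding for bilipschitz conjugacies, controlling it by metric estimates. The main new point, Lemma \ref{l:straight}, is that no estimate is needed. We also need a form of the foliated connectedness of transversals from \cite{MM08,MM14}. Section \ref{s:leaves} gives a short proof of it for all generalized curves.

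We claim nothing about foliations with saddle-nodes. They lie outside the conjecture, and the incompressibility on which the method rests can fail for them \cite{Te}.

\section{Preliminary notions}\label{s:prelim}

From now on $\F$ is a generalized curve and $\E\neq\emptyset$.

\subsection{Adequate curves}
A separatrix is \emph{isolated} if its strict transform meets an invariant component of $\E$. An \emph{adequate curve} is a finite union $S$ of separatrices that contains all the isolated ones, and at least three through each dicritical component. If $\F$ is non-dicritical, $S$ is the union of all separatrices. The divisor $\D=E^{-1}(S)$ has normal crossings, and the singular points of $\F^\sharp$ are the crossings of two invariant components of $\D$. The \emph{valence} of a component is the number of crossings of $\D$ on it.

The map $E$ is the minimal embedded resolution of $S$, cf.\ \cite{CLS}. Indeed, a $(-1)$-component of valence at most two would be invariant, with one or two singular points whose indices add up to $-1$. Its contraction would give a regular point or a reduced singularity, against the minimality of $E$.

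The next lemma is known \cite{ORV,CR}. We recall a proof in the manner of Toma \cite{To}.

\begin{lema}\label{l:sep}
Every cut-component meets the strict transform of a separatrix at a singular point that is not a node.
\end{lema}

\begin{proof}
Let $D_1,\dots,D_n$ be its components. They form a tree, and the two indices at a singular point are inverse to each other. So there are $a_i\in\C^*$ with $a_j=-a_i\,\CS(\F^\sharp,D_i,D_i\cap D_j)$ whenever $D_i$ meets $D_j$. If all the other singular points on the $D_i$ were nodes, the index formula of \cite{CS} would give $\sum_j(D_i\cdot D_j)a_j=\nu_ia_i$ with $\nu_i\ge0$. Then $\sum_{i,j}(D_i\cdot D_j)\bar a_ia_j\ge0$. This is impossible, because the intersection matrix is negative definite.
\end{proof}

A \emph{dead branch} is a maximal chain of components of $\E$, one of valence one and the others of valence two. It is attached to a component of valence at least three, and its self-intersections are at most $-2$. By Lemma \ref{l:sep}, it carries no node and is attached to an invariant component.

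\subsection{Plumbing neighborhoods}
Around the crossings $s$ of $\D$ we choose small disjoint bidiscs $P_s=\{|x|\le1,\ |y|\le1\}$, in which $\D=\{xy=0\}$ and $\F^\sharp$ has one of three forms:
\begin{enumerate}[(i)]
\item $dy=0$, the component $\{x=0\}$ being dicritical;
\item $x\,dy=\lambda y\,dx$ with $\lambda>0$ irrational (a node);
\item $x\,dy=\Lambda(x,y)\,y\,dx$ with $\lambda=\Lambda(0,0)\notin\R_{\ge0}$.
\end{enumerate}
In case (iii) we fix $c\in\C$ with $\operatorname{Re}c=-1$ and $\operatorname{Re}(c\lambda)>0$, and take $P_s$ so small that $\operatorname{Re}(c\Lambda)>0$ on it.

For a component $D$ of $\E$, let $D^\circ$ be $D$ minus the interiors of the bidiscs. Let $\pi:K_D\to D^\circ$ be a thin closed tubular neighborhood, whose projection is a coordinate projection near $\partial D^\circ$. We take its fibers transverse to the leaves if $D$ is invariant, and contained in leaves if $D$ is dicritical. The union $N$ of the $K_D$ and the $P_s$ is a \emph{plumbing neighborhood}. We now write $\D$ for $\D\cap N$, and $A^*$ for $A\setminus\D$.

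The \emph{walls} of $P_s$ are the thin solid tori
\[
W_1=\{|x|=1,\ |y|\le\delta_0\},\qquad W_2=\{|y|=1,\ |x|\le\delta_0\}.
\]
They are fibered by $\pi$ over their core circles. A wall either equals some $K_D\cap P_s$, or has its core on a branch of $S$, in which case we call it \emph{outer}. A wall is \emph{transverse} if its core lies on an invariant component of $\D$. Then $\F^\sharp$ induces on it a foliation $\LL$ by real curves. We orient $\LL$ by the argument $t$ of the coordinate on the core.

The union of the $K_D$ and $P_s$ along a dead branch, including the bidisc at the attaching point, is a \emph{dead piece}. The walls that it contains are called \emph{dead}.

Let $X$ be the universal covering of $N^*$. Its group $\Gamma$ is the local fundamental group of $\C^2\setminus S$. We write $\wt A$ for the preimage of $A^*$ in $X$, and call its connected components the \emph{lifts} of $A$. We use four standard facts on the topology of curves, cf.\ \cite[\S\S4.1, 6.1]{MM12}.
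\begin{enumerate}[(T1)]
\item A dead piece minus $\D$ has the homotopy type of a solid torus. Its meridian curve, drawn in the attaching wall, winds $p\ge2$ times along the core.
\item If the wall $W$ is not dead, then $\pi_1(W^*)\to\Gamma$ is injective. If $D$ is not in a dead branch, the kernel of $\pi_1(K_D^*)\to\Gamma$ is normally generated by the meridian curves of the dead pieces attached to $K_D$.
\item The generator of the fundamental group of a punctured fiber has infinite order in $\Gamma$, since it links $S$ positively.
\item If $\Pi\subset\Gamma$ is the group of an outer wall and $\zeta\Pi\zeta^{-1}\subset\Pi$, then $\zeta\in\Pi$.
\end{enumerate}

On the universal covering of $P_s^*$ we use the \emph{logarithmic coordinates} $(z,w)=(\log x,\log y)$. A map written in such coordinates is \emph{periodic} if it commutes with the translations by $(2\pi i\Z)^2$.

\subsection{Dulac maps}\label{ss:dulac}
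In a bidisc of type (iii), let $\xi$ be the real vector field defined by $c(x\partial_x+\Lambda y\partial_y)$. It is tangent to the leaves. Along its orbits, $\log|x|$ decreases with unit speed, and $\log|y|$ increases with a speed between two positive constants. Hence every orbit in $P_s^*$ runs from $\{|x|=1\}$ to $\{|y|=1\}$, and $\log|xy|$ varies along it by a bounded factor. This has three consequences.
\begin{itemize}
\item The $\xi$-saturations of the punctured neighborhoods of the core of $W_1$, with the axes added, form a fundamental system of neighborhoods of the axes in $P_s$.
\item Such a saturation is the product of a subset of $W_1^*$ by an interval, and its leaves are the products of the leaves of $\LL$ by that interval.
\item The exit map $R:W_1^*\to W_2^*$ is a homeomorphism between punctured neighborhoods of the cores. It preserves $\LL$, and it lifts along the orbits to a periodic map.
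\end{itemize}
The map $R$ reverses the orientation of $\LL$. Indeed, on both walls this orientation is the boundary orientation of the leaves in $P_s$, and $R$ joins opposite sides of a strip.

\subsection{Markings}
A \emph{plumbing isomorphism} is a homeomorphism $G:N\to N'$ with two properties. It maps each $P_s$ onto some $P_{s'}$ by the identity in coordinates, the axes being labelled coherently. It maps each $K_D$ onto some $K_{D'}$ by an isomorphism of disc bundles that preserves the orientations of the base and of the fibers. We put $g=G|_\D$.

\begin{marking}[{\cite{MM11}, see \cite[\S3.5]{MM12}}]
Let $\Psi$ be a germ of homeomorphism of $(\C^2,0)$ that sends $S$ to $S'$ and preserves the orientations of $\C^2$ and of the branches. Then $\Psi$ induces the same isomorphism $\Gamma\to\Gamma'$ as some plumbing isomorphism, up to an inner automorphism.
\end{marking}

The cited statement gives a homeomorphism along $\D$ that respects the bidiscs and the fibrations and is holomorphic at the crossings. In logarithmic coordinates it is periodic, so it is linearly homotopic to the identity on each $P_s^*$, by a homotopy that is fibered on the walls. We spread this homotopy over collars of the walls in the $K_D$ and then make the map linear on fibers. This gives the form above.

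\section{Leaf spaces}\label{s:leaves}

The foliation lifts to $X$. A leaf of a subset of $X$ is a connected component, in the leaf topology, of its intersection with a leaf.

\begin{teo}\label{t:convex}
There is an open neighborhood $U$ of $\D$ in $N$ with the following property. If $W$ is a transverse wall that is not dead, then each leaf of $\wt U$ meets each lift of a fiber of $W$ at most once.
\end{teo}

We divide $N$ into \emph{blocks}. These are the dead pieces, the \emph{dicritical blocks} (a dicritical $K_D$ together with the adjacent bidiscs), and the remaining $K_D$ and $P_s$. The \emph{boundary walls} of a block are its outer walls and the walls that it shares with other blocks. They are all transverse. We call a relatively open subset $V$ of a block \emph{convex} if each leaf of $\wt V$ meets each lift of a boundary wall in a connected, possibly empty, set.

\subsection{Reduction to the blocks}
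Suppose that $U$ is open and meets every block in a convex set. The lifts of the blocks and of their boundary walls are the vertices of a bipartite graph. This graph is a tree, because $X$ is simply connected.

Let $p$ and $q$ lie on one leaf of $\wt U$ and in one lift of $W$. Since the walls are transverse to the leaves, there is a chain $p=p_0,\dots,p_n=q$ as follows. Each $p_i$ lies in a lifted boundary wall $Z_i$, and $p_{i-1},p_i$ lie on one leaf of $\wt U\cap B_i$ for some lifted block $B_i$. Take $n\ge1$ minimal, and suppose that $n\ge2$. Then $B_i\ne B_{i+1}$ by minimality. Also $Z_{i-1}\ne Z_i$, for otherwise convexity would join $p_{i-1}$ to $p_i$ inside $Z_i$, and this step could be merged with an adjacent one. So we have a closed walk without backtracking in a tree, which is absurd.

Thus $n=1$, and convexity joins $p$ to $q$ by an arc of the lifted foliation $\LL$. By (T2) the lift of $W$ is its universal covering. The function $t$ is strictly monotone on the arc and constant on lifted fibers. So $p=q$ if the two points lie in the same lifted fiber.

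\subsection{Construction of convex sets}
Choose in each cut-component a separatrix given by Lemma \ref{l:sep}, and call its outer wall the \emph{root}. The blocks along the cut-component, other than the nodal and dicritical ones, form a tree. Each has an \emph{exit}, the boundary wall on the side of the root. Its other boundary walls are its \emph{entries}.

We prove two things. First, the nodal and dicritical blocks contain convex neighborhoods of $\D$ with arbitrarily small traces on their boundary walls. Second, in each other block, given small enough open neighborhoods of the cores of the entries, there is a convex neighborhood of $\D$ with exactly these traces on the entries. Its trace on the exit can be made arbitrarily small by taking the given ones small enough. This suffices: we fix the required sizes going away from the roots, and then construct the sets going towards the roots. On an entry that is an outer wall, we take any small trace.

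\smallskip\noindent\emph{Nodal and dicritical blocks.} On the boundary components $\{|x|=1\}$ or $\{|y|=1\}$ that carry the boundary walls, remove the points whose fiber coordinate has modulus at least $\delta$. A leaf that still meets a boundary wall is a half-plane or a punctured disc, and it meets the boundary walls exactly along its own boundary. The same holds for its lifts, whose boundaries are connected.

\smallskip\noindent\emph{Bidiscs of type {\rm(iii)}.} Saturate the given trace by $\xi$ and add the axes. Convexity follows from the product structure of Section \ref{ss:dulac}.

\smallskip\noindent\emph{Dead pieces.} For the component of valence one, $D^\circ$ is a disc. So the saturation over it of a small open transversal is a union of closed discs. Extend this set through the successive bidiscs by $\xi$, and over the annuli $D^\circ$ by holonomy along radii. Each step adds an annulus to each leaf. In the end each leaf off $\D$ is a closed disc that meets the exit along its boundary. Discs lift to discs, so the set is convex.

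In particular the trace on the exit is a union of closed leaves of $\LL$, and the holonomy there is periodic, hence linearizable. These closed leaves are therefore primitive in the fundamental group of the punctured wall. As they bound discs in the dead piece, they are its meridian curves.

\smallskip\noindent\emph{Blocks $K_D$.} Let $C_0$ be the core of the exit and $C_1,\dots,C_k$ the cores of the entries. If $k=1$, put $\Sigma=C_1$; this entry is not dead. If $k\ge2$, let $\Sigma$ be the union of $C_1,\dots,C_k$ and of disjoint arcs joining them to an interior point. Then $D^\circ$ is the mapping cylinder of a locally injective map $C_0\to\Sigma$. Let $r:D^\circ\to\Sigma$ be the retraction.

Holonomy along the segments of the cylinder is defined on a small open neighborhood $V_0$ of $\Sigma$ in $\pi^{-1}(\Sigma)$. We require the given traces to lie in $V_0$. Remove from $V_0$ the points of the entries that are not in the given traces, and call the result $V_\Sigma$. Let $V\subset K_D$ be the set of points that the holonomy along the segments carries into $V_\Sigma$. It is an open neighborhood of $D^\circ$ with the given traces, and it is small if $V_0$ is. We check that it is convex.

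A lift of $K_D$ fibers over a covering $\wh D$ of $D^\circ$, with the lifts of the fibers of $\pi$ as fibers. The lifted walls lie over the boundary components of $\wh D$. By (T2), this covering corresponds to the normal subgroup generated by the loops $C_i^{p_i}$, where $C_i$ runs over the dead entries and $p_i$ is given by (T1). Let $\wh\Sigma\subset\wh D$ be the preimage of $\Sigma$. A dead $C_i$ is covered by circles of degree $p_i$, which we call \emph{cycles}. Collapsing each cycle of $\wh\Sigma$ to a point gives a tree $T$.

Let $\ell$ be a leaf of $\wt V$, and $\ell_\Sigma$ its part over $\wh\Sigma$. Then $\ell$ retracts onto $\ell_\Sigma$, and $\ell_\Sigma\to\wh\Sigma$ is a local homeomorphism. Over a cycle, $\ell_\Sigma$ consists of lifted meridian curves, each mapped homeomorphically. After collapsing these, we have a locally injective map from a connected graph to the tree $T$, and such a map is injective. Hence $\ell_\Sigma$ embeds onto the full preimage $A\subset\wh\Sigma$ of a connected subset of $T$. Consequently $\ell$ embeds onto $\wh r^{\,-1}(A)\subset\wh D$, where $\wh r$ is the lift of $r$.

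It remains to see that $\wh r^{\,-1}(A)$ meets each boundary component of $\wh D$ in a connected set. A cycle is either contained in $A$ or disjoint from it. Any other component over an entry embeds in $T$ as a line. A component over $C_0$ maps monotonically onto a line in $T$, because $p_i\ge2$ forces it to enter and leave each cycle by different arcs. In a tree, a connected set meets a line in a connected set. This proves Theorem \ref{t:convex}.\qed

\section{Monodromy of a germ of foliation}\label{s:mon}

The following notions are those of \cite[\S3]{MM12}, with the complex structures forgotten. For an open neighborhood $U$ of $\D$ in $N$, let $Q_U$ be the set of leaves of $\wt U$. The \emph{monodromy} of $\F$ is the action of $\Gamma$ on the inverse system $(Q_U)_U$.

\begin{defin}
A \emph{geometric morphism} between the monodromies of $\F$ and $\F'$ is a pair $(\wt G,h)$ as follows.
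\begin{itemize}
\item $\wt G:X\to X'$ lifts a plumbing isomorphism $G$ under which the dicritical components correspond. We write $\kappa:\Gamma\to\Gamma'$ for the induced isomorphism.
\item $h$ is a $\kappa$-equivariant morphism of inverse systems. Thus for each $U'$ it gives an equivariant map $Q_U\to Q'_{U'}$ for some $U$, and these maps are compatible after shrinking $U$.
\end{itemize}
It is a \emph{geometric conjugation} if $h$ is invertible.
\end{defin}

Once $U'$ is fixed, we write $h(p)\in Q'_{U'}$ for the image of the leaf through $p\in\wt U$.

\begin{defin}
Let $B$ be the core of a transverse wall, a point of such a core, or a set $D^\circ$ with $D$ invariant. A \emph{realization} of $(\wt G,h)$ over $B$ is a germ along $B$ of homeomorphism $\varphi:\pi^{-1}(B)\to\pi'^{-1}(gB)$ that covers $g$ and conjugates the induced foliations, together with a $\kappa$-equivariant lift $\wt\varphi$ such that:
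\begin{enumerate}[(R1)]
\item $\wt\varphi$ and $\wt G$ send each lifted fiber into the same lifted fiber;
\item for each $U'$, the point $\wt\varphi(p)$ lies on the leaf $h(p)$ whenever the projection of $p$ to $N$ is close enough to $\D$.
\end{enumerate}
\end{defin}

Condition (R1) is the normalization arranged in \cite[\S8]{MM12}. We also speak of a realization \emph{on} the wall or fiber $\pi^{-1}(B)$. A \emph{complete system of transversals} consists, for each cut-component, of one fiber of the outer wall of a separatrix as in Lemma \ref{l:sep}.

We always choose logarithmic coordinates over $P_s$ and $P_{s'}$ so that $\wt G$ is induced by the identity. A periodic map then induces a $\kappa$-equivariant map between subsets of $\wt P_s$ and $\wt P_{s'}$. By (T3), condition (R1) on the wall $W_1$ says that $\wt\varphi$ is induced by a periodic map
\begin{equation}\label{e:log}
\wh\varphi(z,w)=(z,\,w+f(x,y)),
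\end{equation}
with $f$ continuous on $W_1^*$ near the core.

\section{Invariance, classification, and proof of Theorem II}

Theorem II follows from two statements, proved in Sections \ref{s:inv} and \ref{s:class}.

\begin{teo}[of invariance]\label{t:inv}
Let $\Psi$ be a conjugacy between $\F$ and $\F'$. Every finite union of separatrices of $\F$ lies in an adequate curve $S$ such that $S'=\Psi(S)$ is adequate and the following holds. There is a geometric morphism, realized over a complete system of transversals, whose isomorphism $\kappa$ is induced by $\Psi$.
\end{teo}

\begin{teo}[of classification]\label{t:class}
Let $(\wt G,h)$ be a geometric morphism realized over a complete system of transversals. Then there is a conjugacy $\Phi:(N,\D)\to(N',\D')$ between the reduced foliations, defined near $\D$, with a $\kappa$-equivariant lift $\wt\Phi$. It extends the given realizations, and it restricts to a realization over $D^\circ$ for every invariant component $D$ of $\E$.
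\end{teo}

\begin{proof}[Proof of Theorem II and of Theorem I(a)]
Blowing down gives (2)$\Rightarrow$(1), and Theorem \ref{t:class} gives (3)$\Rightarrow$(2). Assume (1) and apply the two theorems in turn. The lift $\wt\Phi$ induces an invertible morphism $h_\Phi$ between the systems of leaf spaces. The pair $(\wt G,h_\Phi)$ is a geometric conjugation, realized by $\wt\Phi$ over the transversals. This is (3). The last assertion of Theorem II holds because $\wt\Phi$ is $\kappa$-equivariant. For Theorem I(a), take the restriction of $\Phi$ to $\E$ as the homeomorphism of divisors, and its restriction to a fiber of a wall of $K_D$ as $\psi_D$.
\end{proof}

\section{Proof of the Invariance Theorem}\label{s:inv}

\subsection{The morphism}
A conjugacy sends separatrices to separatrices \cite{CLS}. Let $n$ bound the numbers of isolated separatrices of $\F$ and $\F'$. Choose $S$ so large that $S$ and $S'=\Psi(S)$ are adequate, and that each dicritical component of either foliation meets more than $n$ branches. Let $G$ be given by the Marking Theorem. It preserves the number of branches meeting a component, and an invariant component meets at most $n$. So the dicritical components correspond under $G$. The meridians of the branches form a basis of the first homology group, so $G$ and $\Psi$ induce the same bijection between branches.

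Near each branch, take a real vector field tangent to the leaves that vanishes near the crossing and projects to an inward radial field on the branch. Its flow preserves leaves and pushes the part of the branch in $N$ as close to $\E$ as we wish. After composing $\Psi$ with this flow, we may assume that $\Psi$ is defined near $\D$ and maps the branches in $N$ into the interior of $N'$. Then for every $U'$ there is $U$ with $\Psi(U^*)\subset U'^*$. Choose lifts $\wt\Psi$ and $\wt G$ that induce the same isomorphism $\kappa$. Let $h(p)$ be the leaf through $\wt\Psi(p)$. Then $(\wt G,h)$ is a geometric morphism.

\subsection{The realization}
Let $W=\{|x|=1,\ |y|\le\delta_0\}\subset P_s$ be the outer wall of an isolated separatrix. Near its core, $\Psi$ maps $W^*$ into $P_{s'}^*$. Let $P$ be a lift of $P_s$, with stabilizer $\Pi$, and let $Z\subset P$ be the lift of $W$. By connectedness, $\wt\Psi$ maps the part of $Z$ near the divisor into $\zeta\,\wt G(P)$ for some $\zeta\in\Gamma'$. Equivariance gives $\kappa(\Pi)\subset\zeta\,\kappa(\Pi)\,\zeta^{-1}$. So $\zeta\in\kappa(\Pi)$ by (T4), and this part of $Z$ is mapped into $\wt G(P)$.

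Thus $\wt\Psi$ is given there by a periodic map $(z,w)\mapsto(z+\alpha,w+\beta)$. The function $\alpha$ is a logarithm of $(x'\circ\Psi)/x$, so it extends continuously to the core.

Restrict to the fiber $\{z=0\}$. Slide the point $(\alpha,w+\beta)$ along its leaf, over the segment from $\alpha$ to $0$ in the $z$-plane. As $y\to0$ these segments converge. So the slide is defined for small $y$, and it takes place arbitrarily close to the separatrix. The resulting map $\varphi$ from the fiber $\{x=1\}$ to the fiber $\{x'=1\}$ is a germ of homeomorphism: it is the map induced by $\Psi$ on local leaf spaces, followed by a holonomy map. Its lift commutes with $w\mapsto w+2\pi i$, hence extends equivariantly to all lifts of the fiber. Conditions (R1) and (R2) hold by construction. This proves Theorem \ref{t:inv}.\qed

\section{Proof of the Classification Theorem}\label{s:class}

\subsection{Description of the induction}
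In each cut-component we start from the given transversal. We extend the realization to its outer wall, and then alternately across bidiscs of type (iii) and over the sets $K_D$. We stop at the bidiscs of types (i) and (ii), and at the other outer walls. The cut-component is a tree, so each piece is reached once. Afterwards we fill in the nodal and dicritical blocks.

Fix a neighborhood $U'$ given by Theorem \ref{t:convex} for $\F'$. Since $G$ preserves the dual graph, dead walls correspond to dead walls.

\subsection{Extension along a component}

\begin{lema}\label{l:ext}
\begin{enumerate}[\rm(a)]
\item A realization on a fiber of an outer wall extends to that wall.
\item Let $D$ be invariant. A realization on a wall $W$ of $K_D$ extends over $D^\circ$ if $W$ is not dead, or if $D$ has valence at most two.
\end{enumerate}
\end{lema}

\begin{proof}
Let $B$ be the base over which we want to extend. Let $b$ be the given point of the core in (a), and any point of the core of $W$ in (b). For a path $\gamma$ in $B$ starting at $b$, let $\wt H_\gamma$ be the holonomy along $\gamma$, lifted to $X$ by following the leaves. We claim that for every loop $\gamma$,
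\begin{equation}\label{e:hol}
\wt\varphi\circ\wt H_\gamma=\wt H'_{g\gamma}\circ\wt\varphi
\end{equation}
over a punctured neighborhood of $b$ in its fiber.

Evaluate both sides at a point $p$. By (R2), both values lie on the leaf $h(p)$ of $\wt U'$. By (R1), and because $\wt G$ is a bundle map covering $g$, they lie in the same lifted fiber. If the wall is not dead, they are equal by Theorem \ref{t:convex}. If $D$ has valence at most two, $\gamma$ is homotopic to a loop in the core of $W$. Then \eqref{e:hol} holds because $\wt\varphi$ is fibered and conjugates the foliations on the wall.

Over the endpoint of any path $\gamma$ from $b$, define the extension as $\wt H'_{g\gamma}\circ\wt\varphi\circ\wt H_\gamma^{-1}$. By \eqref{e:hol} this germ depends only on the endpoint. As $B$ is compact, we obtain a germ of fibered conjugacy along $B$. It inherits equivariance, (R1) and (R2), and it agrees with the given realization where that is defined.
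\end{proof}

In the induction we enter $K_D$ through the wall on the side of the initial separatrix. This wall is dead only if $D$ belongs to a dead branch. So the lemma always applies.

\subsection{Nodes correspond to nodes}
Let $s$ be a singular point, and suppose that we have a realization \eqref{e:log} on the wall $W_1$. Write $f(y)$ for $f(1,y)$, and let $H$ be the holonomy of the core on the fiber $\{x=1\}$. The lifted holonomy sends $(0,w)$ to $(2\pi i,\,w+2\pi i\lambda+o(1))$ as $y\to0$, and likewise for $\F'$. Since $\wh\varphi$ conjugates the lifted holonomies,
\begin{equation}\label{e:index}
f(H(y))-f(y)\longrightarrow2\pi i(\lambda'-\lambda)\qquad(y\to0).
\end{equation}

\begin{lema}\label{l:node}
If $s$ or $s'$ is a node, then so is the other, and $\lambda=\lambda'$.
\end{lema}

\begin{proof}
If $s$ is a node, $H$ is a rotation. The function $f$ is bounded on each small circle, so the averages of $f\circ H-f$ along an orbit tend to $0$. Taking the circle smaller and smaller in \eqref{e:index} gives $\lambda'=\lambda$. If $s'$ is a node, use $\wh\varphi^{\,-1}$.
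\end{proof}

\subsection{Straightening a conjugacy between walls}

\begin{lema}\label{l:straight}
Let $W$ and $W'$ be transverse walls. Let $\theta$ be a homeomorphism between punctured neighborhoods of their cores, such that $\theta(p)$ tends to the core if and only if $p$ does. Assume that $\theta$ conjugates the oriented foliations $\LL$ and $\LL'$ and has a periodic lift $\wh\theta$. Then on a smaller punctured neighborhood there is a continuous family of maps $\theta_\sigma$, $0\le\sigma\le1$, with periodic lifts $\wh\theta_\sigma$, such that:
\begin{enumerate}[\rm(a)]
\item $\wh\theta_0=\wh\theta$ and $t\circ\wh\theta_1=t$;
\item each $\theta_\sigma$ is injective and sends leaves into leaves;
\item $\wh\theta_\sigma(p)=\wh\theta(p_\sigma)$, where $p_\sigma$ is joined to $p$ by a leaf arc that tends uniformly to the core as $p$ does.
\end{enumerate}
\end{lema}

\begin{proof}
Let $W_\varepsilon\subset W^*$ be the set where the fiber coordinate has modulus at most $\varepsilon$, and $\wh W_\varepsilon$ its universal covering. Fix $\varepsilon_0$ with $W_{\varepsilon_0}$ in the domain of $\theta$, and let $\varepsilon<\varepsilon_0$. The function $t\circ\wh\theta-t$ descends to $W_\varepsilon$. Let $m$ be the maximum of its absolute value on the boundary torus of $W_\varepsilon$.

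Let $I$ be the leaf of $\wh W_\varepsilon$ through $p$. If $p$ is close enough to the core, the range of $t$ on $I$ contains $[t(p)-m-1,\,t(p)+m+1]$. The function $t\circ\wh\theta$ is strictly increasing on $I$. We claim that it takes a value greater than $t(p)$.

If $I$ has a forward endpoint $q$, then $q$ lies over the boundary torus, and
\[
t(\wh\theta(q))\ge t(q)-m>t(p).
\]
Otherwise $t\to+\infty$ along $I$. Suppose that $t\circ\wh\theta$ stayed bounded above. The union of $\theta(W_\varepsilon)$ and the core of $W'$ is compact, and the core is a leaf. So the leaf arc $\wh\theta(I)$ would converge to a point of $\wh\theta(\wh W_\varepsilon)$. Then $I$ would converge too, which is absurd. This proves the claim. In the same way $t\circ\wh\theta$ takes a value smaller than $t(p)$.

Hence there is a unique $p_\sigma\in I$ with
\begin{equation}\label{e:interp}
t(\wh\theta(p_\sigma))=(1-\sigma)\,t(\wh\theta(p))+\sigma\,t(p).
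\end{equation}
By monotonicity it is the only solution on the leaf of $\wh W_{\varepsilon_0}$ through $p$. So it does not depend on $\varepsilon$, and it depends continuously on $(p,\sigma)$. Put $\wh\theta_\sigma(p)=\wh\theta(p_\sigma)$. This map is periodic, sends leaves into leaves and satisfies (a). As $\varepsilon$ was arbitrary, it satisfies (c).

If $\wh\theta_\sigma(p)=\wh\theta_\sigma(q)$, then $p_\sigma=q_\sigma$, so $p$ and $q$ lie on one leaf of $\wh W_{\varepsilon_0}$. The right side of \eqref{e:interp} is strictly increasing along that leaf. Hence $p=q$. By periodicity $\theta_\sigma$ is injective as well.
\end{proof}

\subsection{Extension across a singular point}

\begin{lema}\label{l:corner}
Let $P_s$ be of type {\rm(iii)}, and let $\varphi_1$ be a realization on one of its walls. Then $\varphi_1$ extends to a continuous injective map $\Phi_s$ from a neighborhood of the axes in $P_s$ into $P_{s'}$. This map has a periodic lift, preserves each axis, sends plaques into leaves, and sends exactly the walls into the walls. On the other wall it is a realization.
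\end{lema}

\begin{proof}
By symmetry we may assume that $\varphi_1$ is given on $W_1$. By Lemma \ref{l:node}, $P_{s'}$ is also of type (iii). Put
\[
\theta=R'\circ\varphi_1\circ R^{-1}:W_2^*\to W_2'^*.
\]
Both Dulac maps reverse the orientation of the leaves, so $\theta$ preserves it. The periodic lifts of the three factors give a periodic lift of $\theta$. It satisfies (R2), because orbits of $\xi$ and $\xi'$ that start near the divisor stay near it.

Apply Lemma \ref{l:straight}, and let $\varphi_2$ be $\theta_1$ extended by the identity on the core. This map is fibered, continuous and injective. By invariance of domain it is a germ of homeomorphism. It satisfies (R1) by part (a) of that lemma and periodicity, and (R2) by part (c). So it is a realization on $W_2$.

To fill in the bidisc, we use the function
\[
\eta=\frac{\log|x|}{\log|xy|}+\frac{1-|x|}{2-|x|-|y|}
\]
on both $P_s$ and $P_{s'}$, near the axes. It increases strictly from $0$ to $2$ along each orbit off the axes. It extends continuously to the punctured axes, where it is still strictly monotone along orbits. Its range is $[0,\frac12)$ on $\{y=0\}$ and $(\frac32,2]$ on $\{x=0\}$. All its limit values at the origin lie in $[\frac12,\frac32]$.

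Let $\sigma(\eta)$ equal $0$ for $\eta\le\frac12$, equal $\eta-\frac12$ for $\frac12\le\eta\le\frac32$, and equal $1$ for $\eta\ge\frac32$. For $p\in P_s^*$ near the axes, let $p_1\in W_1$ and $p_2\in W_2$ be the endpoints of its orbit. Define $\Phi_s(p)$ as the point with $\eta(\Phi_s(p))=\eta(p)$ on the $\xi'$-orbit that ends at $\theta_{\sigma(\eta(p))}(p_2)$.

This map is continuous and has a periodic lift. It preserves the levels of $\eta$ and is injective on each of them. It sends plaques into leaves, because $\theta_\sigma(p_2)$ stays on one leaf when $\sigma$ varies and $p_2$ moves along a leaf. It equals $\varphi_1$ on $W_1$ and $\varphi_2$ on $W_2$.

Near a point of the punctured axis $\{y=0\}$ we have $\eta<\frac12$. There $\Phi_s(p)$ is obtained by following $\xi'$ from $\varphi_1(p_1)$ up to the level $\eta(p)$. This description extends continuously to the punctured axis and gives a homeomorphism of it. The same holds for $\{x=0\}$, using $\varphi_2(p_2)$.

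Finally let $p\to0$. By Lemma \ref{l:straight}(c) and Section \ref{ss:dulac}, $\Phi_s(p)$ approaches the axes. The values $\eta(\Phi_s(p))=\eta(p)$ accumulate only in $[\frac12,\frac32]$, and $\eta$ takes no such value on the punctured axes. So $\Phi_s(p)\to0$, and we put $\Phi_s(0)=0$.
\end{proof}

\subsection{Gluing at nodes and dicritical components}
The induction has now defined $\Phi$ and $\wt\Phi$ on every invariant $K_D$ and every bidisc of type (iii). On the outer walls that remain we take the identity in coordinates.

\smallskip\noindent\emph{Nodes.} By Lemma \ref{l:node}, the two foliations have the same equation $x\,dy=\lambda y\,dx$. The function $u=\log|y|-\lambda\log|x|$ is constant on leaves. It is negative on $W_1$ and positive on $W_2$. The maps already defined on these walls have the form $(z,w+f_1)$ and $(z+f_2,w)$.

The leaves are the lines $w-\lambda z=\text{const}$, so $f_1$ and $f_2$ are constant along the leaves of the walls. These leaves are dense in the tori $u=\text{const}$. Hence $f_1$ and $f_2$ are functions of $u$, defined near $-\infty$ and $+\infty$ respectively. By injectivity, $u+\operatorname{Re}f_1(u)$ and $u-\lambda\operatorname{Re}f_2(u)$ are increasing. After shrinking their domains, extend $f_1$ and $f_2$ continuously, with $f_1(0)=f_2(0)=0$, so that these two functions become homeomorphisms of $(-\infty,0]$ and $[0,+\infty)$. Put
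\[
\wh\Phi(z,w)=
\begin{cases}
(z,\,w+f_1(u))&\text{if }u\le0,\\
(z+f_2(u),\,w)&\text{if }u\ge0.
\end{cases}
\]
This periodic map is a translation on each leaf. It induces a homeomorphism of $\{|y|\le|x|^\lambda\}$ that preserves $x$, and a homeomorphism of $\{|y|\ge|x|^\lambda\}$ that preserves $y$. Together they give a conjugacy on the whole bidisc, axes and origin included.

\smallskip\noindent\emph{Dicritical blocks.} On a dicritical $K_D$ take $\Phi=G$ and $\wt\Phi=\wt G$. This is a conjugacy, since the leaves are the fibers. In an adjacent bidisc, the leaves of the transverse wall $W_1$ are the circles $y=\text{const}$. So the map on that wall is $(x,ye^{f(y)})$, where $y\mapsto ye^{f(y)}$ is an orientation preserving germ of homeomorphism. Extend this germ to a homeomorphism of the unit disc that is the identity on the boundary. After composing with Dehn twists supported away from $0$, we may assume that the continuous extension of $f$ vanishes for $|y|=1$. Put $\wh\Phi(z,w)=(z,w+f(y))$ on the whole bidisc. It agrees with $\wt G$ on $W_2$.

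\smallskip
All these maps, and their equivariant lifts, agree on the walls. They define a continuous injective map $\Phi$ near $\D$ that sends $\D$ onto $\D'$, outer walls into outer walls, and plaques into leaves. By invariance of domain, in the ambient space and in the leaves, $\Phi$ is a germ of homeomorphism that conjugates the foliations. Over each $D^\circ$ it preserves the orientations of the base and of the fibers, so it preserves those of the ambient space and of the leaves. This proves Theorem \ref{t:class}.\qed

\section{Camacho--Sad indices and analytic types}

We complete the proof of Theorem I. The map $\Phi$ is a realization on every wall of every invariant $K_D$. So \eqref{e:index} holds at each singular point of $D$, with $\lambda$ the index along $D$.

\begin{proof}[Proof of Theorem I(b)]
We use two results of P\'erez-Marco on holomorphic germs with multiplier of modulus one. Every small closed disc around the fixed point contains a non-trivial continuum that is invariant under the germ and its inverse \cite{PM97}. If the multiplier is not a root of unity, no other orbit converges to the fixed point \cite{PM95}.

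Suppose that $\lambda$ is real and $\lambda'\ne\lambda$. By \eqref{e:index}, $|f|$ tends to infinity along any forward or backward orbit of $H$ that stays in a small punctured disc. Such an orbit therefore converges to $0$. By the first result, $H$ has a non-trivial orbit that converges to $0$ in both directions. The same holds for the conjugate germ $H'$, so $\lambda'$ is real. By the second result, both germs are parabolic.

Choose $m$ such that $H^m$ and $H'^m$ are tangent to the identity. In an attracting petal of $H^m$, join a point $y$ to $H^m(y)$ by an arc. The iterates of this arc form a path that converges to $0$. By the Leau--Fatou flower theorem, this path and its image under $\Phi$ are both asymptotic to half-lines. The function $\operatorname{Im}f$ is the difference of their arguments, so it is bounded along the path. But by \eqref{e:index} it is unbounded along the orbit of $y$. This contradiction proves (b).
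\end{proof}

\begin{proof}[Proof of Theorem I(c)]
The fibers of the walls are holomorphic transversals. If $D$ has a rigid holonomy group, then $\Phi$ is holomorphic on one such fiber. By holonomy, it is holomorphic on the fibers of all the walls of $K_D$.

This property passes through a bidisc of type (iii). Each point of $W_2^*$ near the core is joined to $W_1^*$ by an orbit of $\xi$. The map $\Phi$ conjugates the holonomy along this orbit to the holonomy along its image, and both are holomorphic. So $\Phi$ is holomorphic on the punctured fibers of $W_2$, hence on the full fibers by continuity. It follows that $\psi_D$ is holomorphic for all $D\subset\mathcal C$.

At a singular point of $\mathcal C$, the function $f$ now extends holomorphically to $y=0$. So \eqref{e:index} gives $\lambda=\lambda'$. If $\lambda\notin\R_{<0}$, both singularities are linearizable by Poincar\'e's theorem. If $\lambda<0$, they have the same index and analytically conjugate holonomies, so they are analytically equivalent by \cite{MaMo}.
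\end{proof}

\end{document}
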